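\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[The Threshold for Localization]{Schr\"odinger Operators Over Hyperbolic Transformations:\\ The Regularity Threshold for Anderson Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a sampling function on a hyperbolic system must be for the associated one-dimensional Schr\"odinger operators to be localized. The threshold is H\"older continuity. For every modulus of continuity weaker than all H\"older moduli, a generic sampling function with this modulus produces purely singular continuous spectrum almost surely, and its Lyapunov exponent vanishes almost everywhere with respect to the density of states. In particular, localization in the Bernoulli--Anderson model is destroyed by arbitrarily small stationary perturbations whose dependence on distant sites decays like $e^{-n/\log n}$. Within the H\"older class the spectrum is pure point, but the finer features of localization are lost. For a generic function in the little $\alpha$-H\"older space, no eigenfunction decays faster than $e^{-\alpha|n|/2}$, whatever the coupling, and at large coupling dynamical localization fails almost surely. We work over subshifts of finite type; the results on the spectral type and on the exponent also hold for hyperbolic toral automorphisms.
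\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

Let $T$ be a homeomorphism of a compact metric space $\Omega$ with an ergodic measure $\mu$. A continuous function $f:\Omega\to\R$ generates the potentials $V_\omega(n)=f(T^n\omega)$ and the operators
$$
[H_{f,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+V_\omega(n)\psi(n)
$$
on $\ell^2(\Z)$. Their transfer matrices and Lyapunov exponent are
$$
A^E_n(\omega)=\prod_{k=n-1}^{0}\begin{pmatrix}E-V_\omega(k)&-1\\1&0\end{pmatrix},\qquad
L_f(E)=\lim_{n\to\infty}\frac1n\int\log\|A^E_n\|\,d\mu .
$$
Put $\CZ_f=\{E:L_f(E)=0\}$. Let $\sigma_{f,\omega}$ be the spectral measure of $\delta_0$. Its average $N_f=\int\sigma_{f,\omega}\,d\mu$ is the density of states measure, whose support $\Sigma_f$ is the almost sure spectrum. The subscript $f$ is dropped when $f$ is fixed.

Unless we say otherwise, $(\Omega,T)$ is an infinite, topologically mixing, two-sided subshift of finite type with a fixed point, $\mu$ is the equilibrium state of a H\"older function, and $d(\omega,\omega')=\exp(-\min\{|n|:\omega_n\ne\omega'_n\})$. Thus $f$ is H\"older continuous when its dependence on distant coordinates decays exponentially.

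The basic example is the Bernoulli shift with $f(\omega)=\lambda\omega_0$, which is localized \cite{CKM}. Potentials that depend on all coordinates were first treated at small coupling \cite{CS,BS}. Avila, Damanik and Zhang \cite{ADZ1} then proved that $\CZ_f$ is discrete for every non-constant H\"older $f$. For $f$ locally constant or small, they went on to prove large deviation estimates, spectral localization, and dynamical localization away from finitely many energies \cite{ADZ2}. Their program asks how much of the randomness of the Anderson model can be given up without losing these properties. We address the other end of this question.

\begin{problem}
How slowly may the dependence of $f$ on distant coordinates decay before positivity of the exponent and localization are lost? Do general H\"older potentials retain the stronger forms of localization?
\end{problem}

A \emph{modulus} is a nondecreasing function $\vartheta:(0,\infty)\to(0,\infty)$ such that $\vartheta(t)\to0$ and $t/\vartheta(t)\to0$ as $t\to0$. Let $c^\vartheta$ be the closure of the Lipschitz functions in the norm
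$$
\|f\|_\vartheta=\|f\|_\infty+[f]_\vartheta,\qquad [f]_\vartheta=\sup_{\omega\neq\omega'}\frac{|f(\omega)-f(\omega')|}{\vartheta(d(\omega,\omega'))}.
$$
For $\vartheta(t)=t^\alpha$ with $0<\alpha<1$ this is the little H\"older space, and we write $c^\alpha$, $\|f\|_\alpha$, $[f]_\alpha$. We call $\vartheta$ \emph{sub-H\"older} if $t^\alpha/\vartheta(t)\to0$ for every $\alpha>0$. For example, $\vartheta(e^{-n})$ may be $e^{-\sqrt n}$ or $e^{-n/\log n}$ for large $n$. Our main result is the following.

\begin{theorem}\label{t:sub}
Let $\vartheta$ be any sub-H\"older modulus. For every $f$ in a residual subset of $c^\vartheta$:
\begin{enumerate}
\item $H_{f,\omega}$ has purely singular continuous spectrum for $\mu$-almost every $\omega$;
\item $N_f(\CZ_f)=1$, while $\CZ_f$ has zero Lebesgue measure.
\end{enumerate}
\end{theorem}

There is no restriction on the size of $f$, and the class of moduli cannot be enlarged to include a H\"older one. Indeed, for non-constant H\"older $f$ we have $N_f(\CZ_f)=0$ by \cite{ADZ1}, and the spectrum is almost surely pure point. The last fact is in \cite{ADZ2} for locally constant or small $f$. We need it in general as a tool, so we include a proof (Proposition~\ref{p:decay}). Thus, among moduli for which $\lim_{t\to0}\log\vartheta(t)/\log t$ exists, localization holds for all non-constant $f\in c^\vartheta$ if the limit is positive, and it fails generically if the limit is zero.

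The phenomenon behind Theorem~\ref{t:sub} is already visible in the H\"older class.

\begin{theorem}\label{t:holder}
Let $0<\alpha<1$. For every $f$ in a residual subset of $c^\alpha$,
$$
L_f(E)\le\alpha/2\quad\text{for $N_f$-almost every }E.
$$
Consequently, for $\mu$-almost every $\omega$, every eigenfunction $\psi$ of $H_{f,\omega}$ satisfies $\liminf_{|n|\to\infty}|n|^{-1}\log(|\psi(n)|+|\psi(n-1)|)\ge-\alpha/2$.
\end{theorem}

So the localization length is generically at least $2/\alpha$, however large the coupling. The condition $2L<\alpha$ is the one under which holonomies are constructed in \cite[Lemma~4.1]{ADZ1}. Where the opposite inequality holds, dynamical localization fails.

\begin{theorem}\label{t:dyn}
Let $0<\alpha<1$. For every $f$ in a residual subset of $c^\alpha$ and $\mu$-almost every $\omega$, the following holds. Let $I$ be an open interval. Suppose that $2L_f(E)>\alpha$ for some $E\in I$ that lies in the spectrum of $H_{f,q}$ for some periodic point $q$. Then for every $p>0$,
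$$
\sup_{t\in\R}\sum_{i=0,1}\sum_{n\in\Z}|n|^p\,\big|\langle\delta_n,e^{-itH_{f,\omega}}\one_I(H_{f,\omega})\delta_i\rangle\big|^2=\infty .
$$
\end{theorem}

The periodic spectra are dense in $\Sigma_f$, and the hypothesis is satisfied at large coupling. In that regime, a generic H\"older potential therefore has a basis of exponentially decaying eigenfunctions but no bounded moments. Its Lyapunov exponent is also discontinuous, so the uniform large deviation estimates of \cite{ADZ2} do not extend to it. These consequences, and the case of toral automorphisms, are in Section~\ref{s:app}.

\begin{remark}
(a) For generic continuous $f$, Avila and Damanik \cite{AD} excluded absolutely continuous spectrum. Boshernitzan and Damanik \cite{BD} excluded eigenvalues when the base has a repetition property, which our systems lack. Localization is unstable under rank one perturbations \cite{DMS,G}, and it need not imply dynamical localization \cite{DJLS}, but the operators in those papers are not typical members of a stationary family. Among all bounded potentials, with the uniform topology, pure point spectrum is generic \cite{AD2}.
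\\[1mm]
(b) Theorem~\ref{t:holder} is related to Bochi's theorem \cite{Bo} and to the discontinuity examples for H\"older and log-H\"older cocycles in \cite{BV,Bu,Sa}. Those results perturb a single cocycle. Here one scalar perturbation has to act at almost all energies at once, with respect to a measure that it changes.
\\[1mm]
(c) Our perturbations depend on both the past and the future, so nothing is claimed for the doubling map. We also do not prove dynamical localization in the region $0<2L<\alpha$.
\end{remark}

\subsection{Strategy of Proofs}

Consider an eigenfunction that is localized near the origin and decays at rate $L$. A change of the potential at distance $n$ moves its eigenvalue by about $e^{-2L|n|}$. If $2L>\alpha$, this dependence can be cancelled by a perturbation that is small in $c^\alpha$. We use this freedom to move a fixed proportion of the eigenvalues onto a fine grid, with exponential precision. Two distant eigenfunctions that are moved to the same grid point are then in resonance, and each true eigenfunction splits evenly between the two sites. Prescribing eigenvalues and solving for the potential is an idea of Craig \cite{Cr} and P\"oschel \cite{P}. Destroying localization by resonant tunneling is familiar from the work of Jitomirskaya and Simon \cite{JS}, where the resonances come from symmetries.

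The splitting lowers the expected sum of the squares of the atoms of $\sigma_{f,\omega}$ by a definite amount. This quantity is upper semicontinuous, as in Simon's Wonderland theorem \cite{Si}. We conclude by looking at its continuity points, as Bochi \cite{Bo} does for the Lyapunov exponent.

Section~\ref{s:prelim} collects background material, and Section~\ref{s:decay} proves that eigenfunctions of H\"older potentials decay at the Lyapunov rate. Section~\ref{s:tune} contains the main construction. Theorems~\ref{t:sub} and~\ref{t:holder} are deduced in Section~\ref{s:I}, and Theorem~\ref{t:dyn} in Section~\ref{s:II}.

\section{Preliminaries}\label{s:prelim}

\subsection{The Setting}

\subsubsection{The Base Dynamics}\label{ss:base}

For a finite interval $J\subset\Z$, let $\CF(J)$ be the finite algebra generated by the coordinates $\omega_n$, $n\in J$. Up to the end of Section~\ref{s:I} we use only the following properties.
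\begin{itemize}
\item[(H1)] $d(T^n\omega,T^n\omega')\le e^{\chi|n|}d(\omega,\omega')$ for all $n\in\Z$. For subshifts, $\chi=1$.
\item[(H2)] The atoms of $\CF([-r,r])$ have diameter at most $Ce^{-c_0r}$, where $c_0>0$.
\item[(H3)] There are $C_0,r_0\ge1$ such that, if $J,J'$ are at distance at least $r_0$, then
$$
C_0^{-1}\mu(X)\mu(X')\le\mu(X\cap X')\le C_0\mu(X)\mu(X'),\qquad X\in\CF(J),\ X'\in\CF(J').
$$
\item[(H4)] The measure $\mu$ is ergodic, non-atomic and fully supported, and $\CZ_f$ is countable for every non-constant H\"older $f$.
\end{itemize}
Property (H3) follows from bounded distortion \cite[Lemma~3.4]{ADZ1} and topological mixing. The last part of (H4) is \cite[Theorem~1.1]{ADZ1}.

\subsubsection{Schr\"odinger Operators}

For a bounded real sequence $W$, let $H_W$ be the operator with potential $W$, and let $H_W^{[a,b]}$ be its Dirichlet restriction to $[a,b]$. For a solution of $H_Wu=Eu$, put $\vec u(n)=(u(n),u(n-1))$, and let $A^E_W(b,a)$ be the matrix that sends $\vec u(a)$ to $\vec u(b)$. We use the following standard facts; see \cite{DF}.

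The Wronskian of two solutions is constant. Hence a solution that is square summable on a half-line is unique up to a factor, and eigenvalues are simple.

There are a measure $\rho$ and real solutions $u_{E,1},u_{E,2}$ such that, for every $n$, the spectral measure of $\delta_n$ is
\begin{equation}\label{e:expansion}
\big(u_{E,1}(n)^2+u_{E,2}(n)^2\big)\,d\rho(E).
\end{equation}
In particular, spectrally almost every $E$ admits a nonzero solution that is $O(1+|n|)$.

If $\CZ_f$ has zero Lebesgue measure, then almost surely there is no absolutely continuous spectrum (Ishii--Pastur). The Thouless formula reads
$$
L(E)=\int\log|E-E'|\,dN(E').
$$
Since $L\ge0$, the integrand is integrable. Thus $N$ has no atoms, and for every $E$,
\begin{equation}\label{e:log}
N([E-t,E+t])\log(1/t)\to0\quad\text{as }t\to0.
\end{equation}

\subsection{Semicontinuity}

For a finite measure $\sigma$, put $\pi(\sigma)=\sum_E\sigma(\{E\})^2$. Define
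$$
\Psi(f)=\int\pi(\sigma_{f,\omega})\,d\mu(\omega),\qquad\Phi(f)=\int L_f\,dN_f .
$$
If $\Psi(f)=0$, then almost surely no $\sigma_{f,T^n\omega}$ has an atom, so $H_{f,\omega}$ has no eigenvalues.

\begin{lemma}\label{l:usc}
In the uniform topology, $f\mapsto L_f\in L^1_{\mathrm{loc}}(\R)$ is continuous, and $\Psi(f)$, $\Phi(f)$ and the Lebesgue measure $|\CZ_f|$ are upper semicontinuous.
\end{lemma}

\begin{proof}
The measure $\sigma_{f,\omega}$ is weakly continuous in $(f,\omega)$, and $N_f$ is weakly continuous in $f$. Since $\pi(\sigma)$ is the $\sigma\times\sigma$ measure of the diagonal, $\pi$ is upper semicontinuous, and so is $\Psi$ by Fatou's lemma. The quantity $\Phi(f)$ is the integral of the upper semicontinuous function $\log|E-E'|$ against $N_f\times N_f$. The map $E'\mapsto\log|\cdot-E'|$ is continuous into $L^1_{\mathrm{loc}}$, which gives the continuity of $L_f$. This implies the claim for $|\CZ_f|$, as $\CZ_f\subset\Sigma_f$ is locally uniformly bounded; compare \cite{AD}.
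\end{proof}

\subsection{Three Elementary Estimates}

The first two are versions of results of Craig and Simon \cite{CrS}. Let $\Omega_0$ be the invariant full measure set on which the forward and backward Birkhoff averages of all continuous functions converge to their means.

\begin{lemma}\label{l:upper}
For $\omega\in\Omega_0$, $E\in\R$ and $\e>0$, there is $C$ such that
$$
\|A^E_W(b,a)\|\le Ce^{L(E)|b-a|+\e\max(|a|,|b|)}
$$
for all $a,b\in\Z$ and all $W$ with $\|W-V_\omega\|_\infty\le1/C$.
\end{lemma}

\begin{proof}
Choose $m$ such that $\phi=\frac1m\log\|A^E_m\|$ has mean less than $L(E)+\e/8$. For $W$ close to $V_\omega$, we have $\log\|A^E_W(k+m,k)\|\le m(\phi(T^k\omega)+\e/8)$ for all $k$. Let $a<b$. Cut $[a,b)$ into blocks of length $m$ in each of the $m$ possible ways and average. This gives
$$
\log\|A^E_W(b,a)\|\le\sum_{a\le k<b}\big(\phi(T^k\omega)+\e/8\big)+C_m .
$$
Now use $\omega\in\Omega_0$. The inverse matrix has the same norm.
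\end{proof}

\begin{lemma}\label{l:count}
Let $W$ and $E$ range over bounded sets. For small $t$ and $n\ge\log(1/t)$, the matrix $H_W^{[1,n]}$ has at most $Cn/\log(1/t)$ eigenvalues in $[E-t,E+t]$.
\end{lemma}

\begin{proof}
Let $\phi$ lie in the corresponding spectral subspace and vanish at all sites congruent to $0$ or $1$ modulo $m$. Solving the inhomogeneous equation from these sites gives $\|\phi\|\le C^m\|(H_W^{[1,n]}-E)\phi\|\le C^mt\|\phi\|$. For $m=\lfloor c\log(1/t)\rfloor$ with $c$ small, this forces $\phi=0$. So the dimension is at most $2n/m+2$.
\end{proof}

\begin{lemma}\label{l:lip}
If $[w]_\alpha<\infty$, then $w$ is a uniform limit of Lipschitz functions $w_k$ with $\|w_k\|_\infty\le\|w\|_\infty$ and $[w_k]_\alpha\le2[w]_\alpha$.
\end{lemma}

\begin{proof}
Put $w_k(\omega)=\inf_{\omega'}(w(\omega')+k\,d(\omega,\omega'))$, and define $t_k$ by $t_k^{1-\alpha}=[w]_\alpha/k$. Then $w_k$ is $k$-Lipschitz, $w_k\ge\min w$, and $0\le w-w_k\le[w]_\alpha t_k^\alpha$. Use the Lipschitz bound at distances below $t_k$, and the last bound at larger distances.
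\end{proof}

\section{Decay of Eigenfunctions}\label{s:decay}

\begin{prop}\label{p:decay}
Let $f$ be H\"older continuous. For $\mu$-almost every $\omega$, the spectral measures of $H_\omega$ are pure point on $\{E:L(E)>0\}$, and every eigenfunction $\psi$ with eigenvalue $E$ in this set satisfies
\begin{equation}\label{e:decay}
\limsup_{|n|\to\infty}|n|^{-1}\log|\psi(n)|\le-L(E).
\end{equation}
\end{prop}

The proof eliminates double resonances, as in \cite{vDK}, but without a large deviation estimate. At a fixed energy, the probabilities of bad events at dyadic scales are summable by the converse Borel--Cantelli lemma. We then transfer this to energies chosen according to the spectral measure.

\begin{proof}
Let $f$ be $\alpha$-H\"older. The measure $\mathbf m(d\omega,dE)=\sigma_\omega(dE)\mu(d\omega)$ has $E$-marginal $N$. Fix $\gamma>0$, an integer $M\ge100$, and $0<\e<\frac14\min(c_0\alpha,\gamma/2)$. Let $S=\{E:L(E)\ge\gamma\}$. The scale $\ell$ runs over large powers of $2$, and $\eta_\ell=e^{-\e\ell}$.

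Call an interval in $\Z$ \emph{$\ell$-regular} for $(\omega,E)$ if the following holds on each of its subintervals $[a,b]$. Every real sequence $\phi$ with $|(H_\omega-E)\phi|\le\eta_\ell|\phi|$ on $[a,b]$ satisfies
\begin{equation}\label{e:regular}
|\phi(n)|\le e^{\e\ell-\gamma\min(n-a,b-n)}\max_{[a-1,b+1]}|\phi|,\qquad a\le n\le b.
\end{equation}
For an energy interval $J$, let $X^\pm_\ell(J)$ be the union of those atoms of $\CF(\pm[7\ell,(M+1)\ell])$ that contain an $\omega$ such that $\pm[8\ell,M\ell]$ is not $\ell$-regular for $(\omega,E')$ for some $E'\in J$. Put
$$
p_\ell(E)=\sum_\pm\mu\big(X_\ell^\pm((E-5\eta_\ell,E+5\eta_\ell))\big).
$$

\smallskip
\noindent\textit{Step I: $\sum_\ell p_\ell(E)<\infty$ for every $E\in S$.}
By Oseledets' theorem, for almost every $\omega$ there are independent solutions $u_\pm$ with $\lim_{|n|\to\infty}\frac1n\log\|\vec u_\pm(n)\|=\mp L(E)$. A suitable multiple $g(m,n)$ of $u_-(\min(m,n))u_+(\max(m,n))$ inverts $H_\omega-E$ on finitely supported sequences. For large $\ell$,
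$$
|g(m,n)|\le e^{\e\ell/3-\gamma|m-n|},\qquad|m|,|n|\le(M+1)\ell .
$$
Let $\omega'$ lie in the same atom as $\omega$, let $|E'-E|<5\eta_\ell$, and let $\phi$ be as in the definition of regularity for $(\omega',E')$. By (H2), $|(H_\omega-E)\phi|\le7\eta_\ell|\phi|$ on $[a,b]$. Apply $g$ to $(H_\omega-E)\one_{[a,b]}\phi$. For $\Theta=\max_{a\le n\le b}e^{\gamma\min(n-a,b-n)}|\phi(n)|$ we obtain
$$
\Theta\le7M\ell\,\eta_\ell e^{\e\ell/3}\,\Theta+4e^{\e\ell/3}\max_{[a-1,b+1]}|\phi|,
$$
which gives \eqref{e:regular} for large $\ell$. So almost surely only finitely many of the events in the definition of $p_\ell(E)$ occur.

Fix a sign, and restrict $\log_2\ell$ to a residue class modulo $M$. By (H3), any two of these events satisfy $\mu(X\cap X')\le C_0\mu(X)\mu(X')$. If their probabilities were not summable, infinitely many would occur with positive probability, by the Kochen--Stone lemma \cite{KS}. This proves Step~I.

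\smallskip
Choose $S_1\subset S_0\subset S$, with $N(S\setminus S_1)$ as small as we please, such that $\int_{S_0}\sum_\ell p_\ell\,dN<\infty$ and $N(J\cap S_0)\ge\frac12N(J)$ for all sufficiently short intervals $J$ centered in $S_1$. This is possible by Step~I and the differentiation theorem for measures on $\R$.

Fix a large $\ell_0$, and then a large integer $x$. Say that $(\omega,E)$ is \emph{good at scale $\ell$} if both intervals $\pm(x+[8\ell,M\ell])$ are $\ell$-regular. Let $\mathcal B_\ell$ be the set of $(\omega,E)\in\Omega\times S_1$ for which $\ell$ is the first scale $\ge\ell_0$ that is not good. Write $\eta=\eta_\ell$. Cover $S_1$ by the open intervals $J$ of radius $\eta$ centered at the points of a maximal $\eta$-separated subset. There are $O(1/\eta)$ of them, and the concentric triples $3J$ overlap at most seven times.

\smallskip
\noindent\textit{Step II: If $(\omega,E)\in\mathcal B_\ell$, $E\in J$, and $\omega'$ is in the atom of $\CF([-x-6\ell,x+6\ell])$ containing $\omega$, then}
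\begin{equation}\label{e:decouple}
\sigma_\omega(J)\le\sigma_{\omega'}(3J)+\eta^2 .
\end{equation}
For $\ell=\ell_0$ this holds once $x$ is large, by the uniform weak continuity of $\omega\mapsto\sigma_\omega$.

Let $\ell>\ell_0$. The intervals $\pm(x+[4\ell,6\ell])$ are $(\ell/2)$-regular for $(\omega,E)$. Since $2\eta\le\eta_{\ell/2}$, the bound \eqref{e:regular} at scale $\ell/2$ applies to all solutions with energy in $J$. Put $P=\one_J(H_\omega)$ and $k=x+5\ell$. Squaring that bound and integrating it as in \eqref{e:expansion}, we get $\|P\delta_n\|^2\le e^{-\gamma\ell}$ for $|n|\in\{k,k+1\}$. With $\Gamma=\one_{[-k,k]}$, it follows that
$$
Y=H_{\omega'}\Gamma P-\Gamma PH_\omega=(V_{\omega'}-V_\omega)\Gamma P+[H_\omega,\Gamma]P
$$
has norm at most $Ce^{-c_0\alpha\ell}+4e^{-\gamma\ell/2}\le\eta^3$. Let $P'=\one_{3J}(H_{\omega'})$ and $Z=(1-P')\Gamma P$, and let $E_J$ be the center of $J$. From
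$$
(H_{\omega'}-E_J)Z-Z(H_\omega-E_J)=(1-P')Y
$$
we obtain $3\eta\|Z\|-\eta\|Z\|\le\eta^3$. Hence
$$
\sigma_\omega(J)=\langle P'\delta_0,\Gamma P\delta_0\rangle+\langle\delta_0,Z\delta_0\rangle\le\sqrt{\sigma_{\omega'}(3J)\,\sigma_\omega(J)}+\eta^2/2,
$$
which implies \eqref{e:decouple}.

\smallskip
\noindent\textit{Step III: Conclusion.}
Let $h_J(\omega)$ be the infimum of $\sigma_{\omega'}(3J)$ over the atom in Step~II, so that $\int h_J\,d\mu\le N(3J)$. If $(\omega,E)\in\mathcal B_\ell$ and $E\in J$, then $T^{\pm x}\omega\in X_\ell^\pm(J)$ for one of the signs. Moreover, $\sum_\pm\mu(X^\pm_\ell(J))\le p_\ell(E')$ for every $E'\in3J$. By \eqref{e:decouple} and (H3),
$$
\mathbf m(\mathcal B_\ell)\le\sum_J\Big(C_0N(3J)\sum_\pm\mu(X^\pm_\ell(J))+\eta^2\Big)\le14C_0\int_{S_0}p_\ell\,dN+C\eta_\ell .
$$
The sum over $\ell\ge\ell_0$ tends to zero as $\ell_0\to\infty$. So $\mathbf m$-almost every $(\omega,E)$ with $E\in S$ is, for some $x$, good at all large scales.

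Let $u=O(1+|n|)$ be a nonzero solution at such an energy. For large $|n|$, apply \eqref{e:regular} at the scale with $M\ell/4\le|n|-x<M\ell/2$. This gives $\limsup|n|^{-1}\log|u(n)|\le-\gamma(1-36/M)$. In particular, $E$ is an eigenvalue. Now let $M\to\infty$, let $\gamma$ range over the positive rationals, and apply the result to all $T^n\omega$.
\end{proof}

\section{Tuning of Eigenvalues and Resonant Pairs}\label{s:tune}

In this section $0<\alpha<1$ and $f\in c^\alpha$ are fixed, and $\beta=\alpha\chi$. We write $\|u\|_*^2=\sum_ne^{\beta|n|}u(n)^2$.

\subsection{Tunable Families}

Call $(\omega,E)\in\Omega_0\times\R$ \emph{admissible} if $2L(E)>\beta$ and $H_\omega$ has a normalized eigenfunction $\psi$ with eigenvalue $E$ that satisfies $\psi(0)>0$ and \eqref{e:decay}. Call a compact set of admissible pairs \emph{uniform} if, on this set,
\begin{itemize}
\item $L(E)\in\R$ and $\psi\in\ell^2$ are continuous;
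\item the convergence in \eqref{e:log} is uniform;
\item for each $\e>0$, a single constant $C$ works in Lemma~\ref{l:upper} and in the bound $|\psi(n)|\le Ce^{-(L(E)-\e)|n|}$.
\end{itemize}
On a uniform set, $\psi$ is also continuous for $\|\cdot\|_*$, and the series defining $\|\psi\|_*$ converges uniformly. By the theorems of Lusin and Egorov, a finite Borel measure on a Borel set of admissible pairs is carried by a uniform subset, up to an arbitrarily small error.

\begin{definition}
Let $B,Q\ge1$. A \emph{$(B,Q)$-tunable family} consists of a compact set $K\subset\Omega$ with $\mu(K)>0$, a function $E(\cdot)$ on $K$ whose graph is uniform, and an integer $R\ge0$, subject to the conditions below. Here $\psi_\omega$ is the eigenfunction for $E(\omega)$, and $u[m]=\sum_{|n-m|\le R}u(n)^2$.
\begin{itemize}
\item[(T1)] $\psi_\omega[0]\ge1/B$ for $\omega\in K$.
\item[(T2)] $T^mK\cap K=\varnothing$ for $0<|m|\le2R$, and for $\omega\in K$,
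$$
\sum_{m\ne0,\ T^m\omega\in K}e^{\beta|m|}\psi_\omega[m]\le\frac1{10B}.
$$
\item[(T3)] $E(K)$ is contained in an open set $I$ with $N(I)\le Q\mu(K)$.
\end{itemize}
\end{definition}

The goal of this section is the following statement.

\begin{prop}\label{p:main}
There is $c(B,Q)>0$, depending only on $B$, $Q$ and $C_0$, with the following property. Given a $(B,Q)$-tunable family, there are Lipschitz functions $w_j$ with $\|w_j\|_\alpha\to0$ and Borel sets $G_j\subset K$ with $\mu(G_j)\ge c(B,Q)\mu(K)$ such that:
\begin{itemize}
\item[$(\star)$] Suppose that, along a subsequence, $\omega\in G_j$ and $\psi_j$ is a real normalized eigenfunction of $H_{f+w_j,\omega}$ whose eigenvalue tends to $E(\omega)$. Then every weak limit point $\psi$ of $(\psi_j)$ has $\|\psi\|^2\le1/2$.
\end{itemize}
\end{prop}

We first give two sources of tunable families. The first controls $\mu(K)$, and the second has universal constants.

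\begin{lemma}\label{l:famA}
Suppose that for all $\omega$ in a set of measure at least $\gamma>0$ there is an admissible pair $(\omega,E)$ with $\psi(0)^2\ge1/B$ and $\|\psi\|_*^2\le2$. Then there is a $(B,400B/\gamma)$-tunable family with $R=0$ and $\mu(K)\ge\gamma/(400B)$.
\end{lemma}

\begin{proof}
Take the least such $E$ for each $\omega$, and restrict to a compact set $K_0$ of measure at least $\gamma/2$ over which the graph is uniform. Choose $m_0$ such that $\sum_{|m|>m_0}e^{\beta|m|}\psi_\omega(m)^2\le1/(20B)$ on $K_0$. Periodic points have measure zero. So, up to a null set, $K_0$ is a countable disjoint union of Borel sets $Y_i$ with $T^mY_i\cap Y_i=\varnothing$ for $0<|m|\le m_0$.

Keep each $Y_i$ independently with probability $1/(80B)$. Consider the sum of $e^{\beta|m|}\psi_\omega(m)^2$ over those $0<|m|\le m_0$ for which $T^m\omega$ is kept. Given that $\omega$ is kept, its expectation is at most $1/(40B)$, so it is at most $1/(20B)$ with probability at least $1/2$. Hence for some outcome the kept points with this property have measure at least $\gamma/(320B)$. Let $K$ be a large compact subset of them, and take $I=\R$.
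\end{proof}

\begin{lemma}\label{l:famB}
Let $I_0$ be open, and suppose that $N(I_0\cap\{2L>\beta\})>0$. Then there is a $(2,4)$-tunable family with $E(K)\subset I_0$.
\end{lemma}

\begin{proof}
Define the center of an eigenfunction to be the leftmost point where its modulus is maximal. Let $\mathbf m'$ be the integral over $\mu$ of the counting measure on the admissible pairs with center $0$. By Proposition~\ref{p:decay} and the invariance of $\mu$, for every Borel set $J\subset\{2L>\beta\}$,
$$
N(J)=\sum_{x}\int\sum_{\substack{E\in J\\ \text{center }x}}\psi(0)^2\,d\mu=\int\sum_{\substack{E\in J\\ \text{center }0}}\sum_x\psi(-x)^2\,d\mu=\mathbf m'(\Omega\times J).
$$
Choose a uniform set $\CC\subset\Omega\times I_0$ of pairs with center $0$ such that $\mathbf m'(\CC)>\frac12\mathbf m'(\Omega\times I_0)$. The $E$-marginal of $\mathbf m'|_\CC$ has density greater than $1/2$ with respect to $N$ on a set of positive measure. By differentiation, there is $E_0$ such that
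$$
\mathbf m'(\CC\cap(\Omega\times J))\ge N(J)/2>0
$$
for all short closed intervals $J$ centered at $E_0$. Choose $R$ such that $\psi[0]\ge1/2$ on $\CC$. Then choose $m_0\ge2R$ such that $\sum_{|m|>m_0}e^{\beta|m|}\psi[m]\le1/20$ on $\CC$.

We claim that for $J$ short enough, the conditions $(\omega,E),(T^m\omega,E')\in\CC$, $E,E'\in J$ and $|m|\le m_0$ force $m=0$ and $E=E'$. Otherwise, shrink $J$ and pass to a limit in $\CC$ with $m$ fixed. If $m\ne0$, we obtain an eigenfunction with two centers. If $m=0$, we obtain orthogonal unit vectors with a common limit. Both are impossible.

So $\CC\cap(\Omega\times J)$ is a graph over a compact set $K$ that satisfies (T1), (T2) and $\mu(K)\ge N(J)/2$. For (T3), take an open $I\supset J$ with $N(I)\le2N(J)$.
\end{proof}

\subsection{Estimates at Short Range}

We now fix a tunable family and begin the proof of Proposition~\ref{p:main}. Put
$$
L_\omega=L(E(\omega)),\qquad u_\omega=\psi_\omega/\psi_\omega(0),\qquad D=4B+3 .
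$$
Fix $0<\e<\frac1{100}\min_KL_\omega$ with $2(\min_KL_\omega-10\e)>\beta$.

By compactness, $K$ has an open neighborhood $O$ such that $T^mO\cap O=\varnothing$ for $0<|m|\le2R$ and
\begin{equation}\label{e:sparse}
\sum_{m\ne0,\ T^m\omega\in O}e^{\beta|m|}\psi_\omega[m]\le\frac1{9B},\qquad\omega\in K.
\end{equation}
Indeed, suppose that $\omega_k\to\omega$ in $K$ and that $O_k$ shrinks to $K$. If $T^m\omega_k\in O_k$ infinitely often, then $T^m\omega\in K$, so dominated convergence and (T2) apply.

Since $f\in c^\alpha$, we have $|f(\omega)-f(\omega')|=o(d(\omega,\omega')^\alpha)$. By (H1) and dominated convergence, as $d(\omega,\omega')\to0$,
\begin{equation}\label{e:little}
\sum_n|V_\omega(n)-V_{\omega'}(n)|\,e^{-2(\min_KL_\omega-10\e)|n|}=o(d(\omega,\omega')^\alpha).
\end{equation}
For $\omega,\omega'\in K$, we have $(E(\omega)-E(\omega'))\langle\psi_\omega,\psi_{\omega'}\rangle=\langle(V_\omega-V_{\omega'})\psi_\omega,\psi_{\omega'}\rangle$, and the inner product on the left tends to $1$. Therefore
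\begin{equation}\label{e:Eholder}
|E(\omega)-E(\omega')|=o(d(\omega,\omega')^\alpha).
\end{equation}

The construction depends on a parameter $\eta\to0$, which is always taken small enough. From now on, the constants $C,c$ are independent of $\eta$, and $o(\cdot)$ refers to $\eta\to0$, uniformly in all other variables. Let $r=\lceil\Lambda\log(1/\eta)\rceil$. Here $\Lambda\ge1$ is so large that $e^{-\e r}\le\eta^{10}$, and that $f$ and $E(\cdot)$ vary by at most $\eta^3$ on each atom of $\CF([-r,r])$.

Let $v_\omega$ be the solution for $(V_\omega,E(\omega))$ with $v_\omega(0)=0$ and $v_\omega(1)=1$. Its Wronskian with $u_\omega$ has modulus $1$. So for every $\e'>0$,
\begin{equation}\label{e:v0}
c_{\e'}e^{(L_\omega-\e')|n|}\le\|\vec v_\omega(n)\|\le C_{\e'}e^{(L_\omega+\e')|n|},\qquad n\in\Z.
\end{equation}

\begin{lemma}\label{l:short}
Let $\omega\in K$ and $\|W-V_\omega\|_\infty+|E'-E(\omega)|\le D\eta$. Let $v$ solve $H_Wv=E'v$ with $v(0)=0$ and $v(1)=1$. Then $\|\vec v(n)\|\le Ce^{(L_\omega+\e)|n|}$ for all $n$, and $\|\vec v(n)\|\ge ce^{(L_\omega-\e)|n|}$ for $|n|\le20r$. In particular,
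\begin{equation}\label{e:tiny}
\|\one_{[1,5r]}v\|\le\eta^3\|\one_{[1,10r]}v\|,
\end{equation}
and the same holds on the negative half-line.
\end{lemma}

\begin{proof}
The upper bound is Lemma~\ref{l:upper}. Apply that lemma with $\e'=1/(100\Lambda)$ to the telescoping sum for the difference of the transfer matrices. Together with \eqref{e:v0}, this gives
$$
\|\vec v(n)-\vec v_\omega(n)\|\le C\eta(1+|n|)e^{3\e'|n|}\|\vec v_\omega(n)\|.
$$
For $|n|\le20r$ the factor in front is $o(1)$, which gives the lower bound. The ratio of the two norms in \eqref{e:tiny} is then at most $Cre^{-(5L_\omega-15\e)r}\le\eta^3$.
\end{proof}

For $\xi\in\R$, let $K_\xi=\{\omega\in K:|E(\omega)-\xi|\le\eta\}$. Let $\hat K_\xi$ be the union of the atoms of $\CF([-3r,3r])$ that meet $K_\xi$. Call an interval $J\subset\Z$ \emph{obstructed} for $(\omega,\xi)$ if there is a unit vector $\phi$ supported in $J$ with $\|(H_\omega-\xi)\phi\|\le D\eta$.

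\begin{lemma}\label{l:sep}
{\rm(a)} If $T^k\omega\in\hat K_\xi$, then $[k-r,k+r]$ is obstructed for $(\omega,\xi)$.

{\rm(b)} Distinct visits of an orbit to $\hat K_\xi$ are more than $r$ steps apart.
\end{lemma}

\begin{proof}
Suppose that $T^k\omega$ and $\omega'\in K_\xi$ lie in the same atom of $\CF([-2r,2r])$. Then $\phi=\one_{[k-r,k+r]}\psi_{\omega'}(\cdot-k)$ satisfies
\begin{equation}\label{e:quasi}
\|\phi\|=1-o(1),\qquad\|(H_\omega-E(\omega'))\phi\|\le C\eta^3 .
\end{equation}
This proves (a).

Suppose that (b) fails, with visits at times $0$ and $k$, where $0<k\le r$. Replace the point at time $0$ by some $\omega\in K_\xi$ from its atom of $\CF([-3r,3r])$. Then $T^k\omega$ still shares an atom of $\CF([-2r,2r])$ with some $\omega'\in K_\xi$. By \eqref{e:quasi}, $g=(H_\omega-E(\omega))\phi$ has norm at most $3\eta$, and it is supported in $[-3r,3r]$. For $n>0$ we have
$$
\phi(n)=\phi(0)u_\omega(n)-\sum_{m>0}v_\omega(\min(m,n))\,u_\omega(\max(m,n))\,g(m),
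$$
because the difference of the two sides is a square summable solution that vanishes at $0$. There is a similar formula for $n<0$.

Using the uniform bounds with $\e'=1/(100\Lambda)$, we see that the kernel is at most $\eta^{-1/2}$ for $m,n\le3r$. Hence $\|\phi-\phi(0)u_\omega\|=o(1)$, and so $\phi=\pm\psi_\omega+o(1)$. By (T1) for $\omega'$, we get $\psi_\omega[k]\ge1/B-o(1)$. Since $T^k\omega\in O$, this contradicts \eqref{e:sparse}.
\end{proof}

\subsection{Existence of Resonant Pairs}

Let $\xi$ range over one of the grids $4\eta\Z$ and $2\eta+4\eta\Z$, chosen so that $\sum_\xi\mu(K_\xi)\ge\mu(K)/2$. The sets $\hat K_\xi$ are disjoint, and
\begin{equation}\label{e:near}
|E(\omega)-\xi|\le\eta+\eta^3\quad\text{for }\omega\in K\cap\hat K_\xi .
\end{equation}
Their union $\hat K$ satisfies $\mu(\hat K\setminus K)=o(1)$, because $K$ is compact. Put
$$
\rho_\xi=\mu(\hat K_\xi),\qquad\nu_\xi=N([\xi-4D\eta,\xi+4D\eta]).
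$$
By (T3), the sum of $\nu_\xi$ over all $\xi$ with $K_\xi\ne\varnothing$ is at most $3DQ\mu(K)$. We \emph{retain} those $\xi$ for which
$$
0<\rho_\xi\le2\mu(K\cap\hat K_\xi)\qquad\text{and}\qquad\nu_\xi\le24DQ\rho_\xi .
$$
The others contribute at most $o(1)+\mu(K)/8$ to $\sum\rho_\xi$. So the retained $\xi$ satisfy $\sum\rho_\xi\ge\mu(K)/4$.

For retained $\xi$, \eqref{e:near} and \eqref{e:log} give $\rho_\xi\le CN([\xi-2\eta,\xi+2\eta])=o(1/r)$. Define
$$
\kappa=(704\,C_0^3DQ)^{-1},\qquad\ell=\ell_\xi=\lfloor\kappa/\rho_\xi\rfloor .
$$
Then $r=o(\ell)$. For $2\ell<y\le3\ell$, let $P_{\xi,y}$ be the set of $\omega\in\hat K_\xi\cap T^{-y}\hat K_\xi$ for which none of the intervals
$$
J_1=[-4\ell,-5r],\qquad J_2=[5r,y-5r],\qquad J_3=[y+5r,y+4\ell]
$$
is obstructed for $(\omega,\xi)$. We call $(\omega,y)$ a \emph{resonant pair} if $\omega\in P_{\xi,y}\cap K\cap T^{-y}K$ for a retained $\xi$. Let $G$ be the set of all $\omega$ that occur in this way.

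\begin{lemma}\label{l:pairs}
We have $\mu(G)\ge\kappa\mu(K)/(100C_0)$.
\end{lemma}

\begin{proof}
For $J=[a,b]$, let $X(J)$ be the union of the atoms of $\CF([a-r,b+r])$ that contain a point for which $J$ is obstructed. For $\omega\in X(J)$, some unit vector $\phi$ supported in $J$ has $\|(H_\omega-\xi)\phi\|\le2D\eta$. The spectral projection $P$ of $H_\omega$ for $[\xi-4D\eta,\xi+4D\eta]$ then satisfies $\sum_{n\in J}\langle\delta_n,P\delta_n\rangle\ge\|P\phi\|^2\ge3/4$. Taking expectations,
$$
\mu(X(J))\le\tfrac43|J|\nu_\xi\le32DQ|J|\rho_\xi .
$$
The three intervals have total length at most $11\ell$. The events $\hat K_\xi$, $T^{-y}\hat K_\xi$ and $X(J_i)$ depend on intervals at mutual distance at least $r\ge r_0$. By (H3),
$$
\mu(P_{\xi,y})\ge C_0^{-1}\rho_\xi^2-C_0^2\rho_\xi^2\cdot352DQ\kappa=\rho_\xi^2/(2C_0).
$$
Since $\ell\rho_\xi\ge\kappa/2$, summing gives $\sum_{\xi,y}\mu(P_{\xi,y})\ge\kappa\mu(K)/(16C_0)$.

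If $\omega\in P_{\xi,y}\cap P_{\xi,y'}$ with $y<y'$, then $y'-y<6r$, since otherwise $J_3$ would be obstructed by Lemma~\ref{l:sep}(a). By Lemma~\ref{l:sep}(b), each point thus lies in at most six of the sets $P_{\xi,y}$. The same argument with $J_1$ shows that each point lies in at most six of the sets $T^yP_{\xi,y}$. Therefore
$$
6\mu(G)\ge\sum_{\xi,y}\mu(P_{\xi,y})-12\mu(\hat K\setminus K),
$$
and the lemma follows.
\end{proof}

\subsection{Stability of Solutions}

Next we show that the absence of obstructions preserves the growth rate of solutions under every perturbation of size $4B\eta$. The distances involved are much larger than $\log(1/\eta)$, so we compare determinants instead of transfer matrices.

\begin{lemma}\label{l:growth}
Let $\omega\in K\cap\hat K_\xi$ and $\|W-V_\omega\|_\infty\le4B\eta$. Suppose that $[5r,b]$ is not obstructed for $(\omega,\xi)$. Then the solution of $H_Wv=\xi v$ with $v(0)=0$ and $v(1)=1$ satisfies $\|\vec v(n)\|\ge ce^{(L_\omega-3\e)n}$ for $1\le n\le b+1$.
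\end{lemma}

\begin{proof}
By Lemma~\ref{l:short}, it suffices to bound $\vec v(n+1)$ for $10r\le n\le b$. Let $E_i$ be the eigenvalues of $H_W^{[1,n]}$ in increasing order, and let $\phi_i$ be the normalized eigenvectors. Call $i$ \emph{exceptional} if $|E_i-\xi|\le\eta$. In that case $\|\one_{[1,5r]}\phi_i\|\le\eta^3$, by \eqref{e:tiny}.

Let $\phi$ be a unit vector in the span of at most two exceptional eigenvectors. Then
$$
\|(H_\omega-\xi)\one_{[5r,n]}\phi\|\le(4B+1)\eta+|\phi(n)|+C\eta^3 .
$$
Since $[5r,b]$ is not obstructed, we must have $|\phi(n)|>\eta$. It follows that there is at most one exceptional index $i$, and that it satisfies $|\phi_i(n)|>\eta$.

Let $\Pi'$ be the product of $|\xi-E_i|$ over the other indices. We have
$$
v(n+1)=\prod_i(\xi-E_i),\qquad v(n)=\sum_i\phi_i(n)^2\prod_{k\ne i}(\xi-E_k).
$$
If no eigenvalue is within $\eta^4$ of $\xi$, then $|v(n+1)|\ge\eta^4\Pi'$. Otherwise, $|v(n)|\ge(\eta^2-\eta^3)\Pi'$. In both cases,
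\begin{equation}\label{e:det1}
\|\vec v(n+1)\|\ge\eta^4\Pi' .
\end{equation}

Let $E_i^0$ be the eigenvalues of $H_{V_\omega}^{[1,n]}$ in increasing order. Put $z=E(\omega)+\sqrt{-1}\,\eta$ and $\Pi=\prod_i|z-E_i^0|$. Clearly $\Pi\ge|v_\omega(n+1)|$. The $(n,n)$ entry of the resolvent at $z$ has modulus at most $1/\eta$, so
$$
\Pi\ge\eta\,\big|\det(z-H_{V_\omega}^{[1,n-1]})\big|\ge\eta|v_\omega(n)|.
$$
Thus
\begin{equation}\label{e:det2}
\Pi\ge\tfrac12\eta\|\vec v_\omega(n+1)\| .
\end{equation}

Finally, $|E_i-E_i^0|\le4B\eta$, and hence $|z-E_i^0|\le|\xi-E_i|+D\eta$. By Lemma~\ref{l:count}, only $o(n)$ of the $E_i$ are within $\sqrt\eta$ of $\xi$. The exceptional factor of $\Pi$, if there is one, is at most $1$. Therefore
$$
\Pi\le(1+D\sqrt\eta)^n(1+D)^{o(n)}\,\Pi'\le e^{\e n}\Pi' .
$$
Combine this with \eqref{e:det1}, \eqref{e:det2}, \eqref{e:v0} and $\eta^5\ge e^{-\e n}$.
\end{proof}

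Each resonant pair $(\omega,y)$ has two \emph{ends}, namely $(\omega,y)$ and $(T^y\omega,-y)$. We describe the next construction for ends with $y>0$; for $y<0$ it is the mirror image. Let $w$ be a continuous function with $\|w\|_\infty\le4B\eta$, and put $W(n)=(f+w)(T^n\omega)$. Let $v$ be as in Lemma~\ref{l:growth}.

\begin{lemma}\label{l:u}
There is a unique function $u$ on $[-4\ell,y]$ such that $u(0)=1$, $u(y)=0$,
$$
(H_W-\xi)u=0\quad\text{on }(-4\ell,y)\setminus\{0\},
$$
and $\vec u(-4\ell+1)\perp\vec v(-4\ell+1)$. Extended by zero, it satisfies
\begin{equation}\label{e:u}
|u(n)|\le Ce^{-(L_\omega-10\e)|n|},\qquad|u(y-1)|\ge ce^{-3(L_\omega+\e)\ell},\qquad\|u-u_\omega\|_*=o(1).
\end{equation}
For fixed $\eta$, the function $u$ depends continuously on $w$, uniformly over all ends.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:growth} to $J_2$, and its mirror image to $J_1$. The last $5r=o(y)$ steps before $y$ cost a factor of at most $e^{o(y)}$. So
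$$
\|\vec v(n)\|\ge ce^{(L_\omega-4\e)|n|},\qquad-4\ell<n\le y .
$$
The matrix $H_W^{[1,y-1]}$ has no eigenvalue within $\eta$ of $\xi$. Indeed, by \eqref{e:tiny} at $\omega$ and at $T^y\omega$, such an eigenvector would have norm at most $\eta^3$ on both $[1,5r]$ and $[y-5r,y-1]$, so its restriction would obstruct $J_2$. Hence $|v(y-1)|\le|v(y)|/\eta$, and $|v(y)|\ge ce^{(L_\omega-5\e)y}$.

These lower bounds give existence and uniqueness. They also give continuity, since $u$ is a rational function of finitely many values of $W$ whose denominators are bounded below.

On each side of $0$, the Wronskian of $u$ and $v$ has modulus $1$. In particular $|u(y-1)|=1/|v(y)|$, and the second bound in \eqref{e:u} follows from Lemma~\ref{l:short}.

For $1\le n\le y$, write $\vec u(n)=t_n\vec v(n)+z_n$ with $z_n\perp\vec v(n)$. Then $\|z_n\|=1/\|\vec v(n)\|$. Applying one transfer matrix gives $|t_{n+1}-t_n|\le C\|\vec v(n)\|^{-2}$. Also $|t_y|\le\|\vec u(y)\|/\|\vec v(y)\|\le Ce^{-(2L_\omega-9\e)y}$. Summing, we get $|t_n|\le Ce^{-(2L_\omega-9\e)n}$. With the upper bound for $v$, this proves the first bound in \eqref{e:u} for $n>0$. The negative side is the same, and there the last coefficient is zero.

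Finally, let $\eta\to0$ and $\omega\to\omega_*\in K$. Any pointwise limit of $u$ equals $1$ at the origin and is a decaying solution for $(V_{\omega_*},E(\omega_*))$ on each half-line. So it equals $u_{\omega_*}$. By the first bound, the convergence holds in $\|\cdot\|_*$. Since $K$ is compact, this proves the third claim.
\end{proof}

\subsection{Construction of the Perturbation}

For an end $(\omega,y)$, define
$$
\Delta_w(\omega,y)=-[(H_W-\xi)u](0),\qquad s(\omega)=e^{-4(L_\omega-10\e)\ell}.
$$
Note that $\xi$ and $\ell$ are determined by $\omega$, and that $s(\omega)=o(\eta)$. We want to make $\Delta_w$ almost zero at all ends simultaneously.

\begin{lemma}\label{l:fixed}
Let $\zeta>0$. For all small $\eta$, there is a Lipschitz function $w$ with $\|w\|_\infty\le4B\eta$ and $[w]_\alpha\le C\zeta$ such that $|\Delta_w(\omega,y)|\le Cs(\omega)$ at every end. The constant $C$ is independent of $\zeta$.
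\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of functions $\tau$ on $\Omega$ that vanish outside $O$ and satisfy $\|\tau\|_\infty\le4B\eta$ and $[\tau]_\alpha\le\zeta$. It is convex and compact in the uniform topology. To $\tau\in\mathcal K$ we associate
$$
w=\sum_{|k|\le R}\tau\circ T^{-k},\qquad\text{so that}\qquad w(T^n\omega)=\sum_{|m-n|\le R}\tau(T^m\omega).
$$
The summands have disjoint supports, so $\|w\|_\infty\le4B\eta$. Also $[w]_\alpha\le C\zeta$.

Put $b(\omega)=u_\omega[0]$. By (T1) and \eqref{e:sparse},
\begin{equation}\label{e:b}
\|u_\omega\|^2\le Bb(\omega),\qquad\sum_{m\ne0,\ T^m\omega\in O}e^{\beta|m|}u_\omega[m]\le b(\omega)/9 .
\end{equation}
Fix a positive Lipschitz function $\tilde b$, independent of $\eta$, with $|b/\tilde b-1|\le1/10$ on $K$. On the set of ends, define
$$
F_\tau(\omega,y)=\tau(\omega)+\Delta_w(\omega,y)/\tilde b(\omega).
$$

\smallskip
\noindent\textit{Step I: Size.} Green's identity for $u$ and $u_\omega$ on $[-2\ell,2\ell]$ gives
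$$
\Delta_w(\omega,y)=\sum_{|n|\le2\ell}\big(\xi-E(\omega)-w(T^n\omega)\big)u(n)u_\omega(n)+O(s(\omega)).
$$
Insert the formula for $w$, separate the term $m=0$, and use \eqref{e:near}, \eqref{e:u} and \eqref{e:b}. We obtain
$$
|\Delta_w(\omega,y)+\tau(\omega)b(\omega)|\le\big(2B+\tfrac49B\big)\eta\,b(\omega)+o(\eta).
$$
Hence $|F_\tau|\le\frac1{10}\cdot4B\eta+\frac{11}{10}\cdot\frac{22}9B\eta+o(\eta)\le4B\eta$.

\smallskip
\noindent\textit{Step II: Regularity.} We claim that for any two ends,
\begin{equation}\label{e:Fholder}
|F_\tau(\omega,y)-F_\tau(\omega',y')|\le\zeta\,d(\omega,\omega')^\alpha+C_1s(\omega)+C_1s(\omega').
\end{equation}
Write $d=d(\omega,\omega')$. By Step~I we may assume that $\zeta d^\alpha<8B\eta$. Then $|E(\omega)-E(\omega')|=o(\eta)$ by \eqref{e:Eholder}. By \eqref{e:near}, the two ends have the same $\xi$, and hence the same $\ell$. Let $u,u'$ be the corresponding functions from Lemma~\ref{l:u}. Green's identity gives
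$$
\Delta_w(\omega,y)-\Delta_w(\omega',y')=-\sum_{|n|\le2\ell}\big(W(n)-W'(n)\big)u(n)u'(n)+O(s(\omega)+s(\omega')).
$$
The functions $u,u',u_\omega,u_{\omega'}$ are $o(1)$-close in $\|\cdot\|_*$. The sum has three parts.
\begin{itemize}
\item The contribution of $f$ is $o(1)d^\alpha$, by \eqref{e:little}.
\item The contribution of the term $m=0$ in $w$ is $(\tau(\omega)-\tau(\omega'))(b(\omega)+o(1))$.
\item For $m\ne0$, we have $|\tau(T^m\omega)-\tau(T^m\omega')|\le\zeta e^{\beta|m|}d^\alpha$, and this difference vanishes unless $T^m\omega\in O$ or $T^m\omega'\in O$. By \eqref{e:b} at $\omega$ and at $\omega'$, these terms contribute at most $(\frac29b(\omega)+o(1))\zeta d^\alpha$.
\end{itemize}
Replacing $\tilde b(\omega')$ by $\tilde b(\omega)$ in $F_\tau(\omega',y')$ costs $O(\eta d)$. Altogether, the left side of \eqref{e:Fholder} is at most
$$
\big(\tfrac1{10}+\tfrac{11}{10}\cdot\tfrac29+o(1)\big)\zeta d^\alpha+O(s(\omega)+s(\omega')),
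$$
which proves the claim.

\smallskip
\noindent\textit{Step III: Extension and fixed point.} Enlarge the set of ends by the points of $\Omega\setminus O$, and put $F_\tau=s=0$ at these points. Then \eqref{e:Fholder} remains true, because $K$ is at positive distance from $\Omega\setminus O$ and $\eta$ is small. Following McShane's extension formula, put
$$
\bar F_\tau(x)=\inf\big(F_\tau(\omega,y)+C_1s(\omega)+\zeta\,d(x,\omega)^\alpha\big),\qquad x\in\Omega,
$$
where the infimum is over the enlarged set. Then $[\bar F_\tau]_\alpha\le\zeta$. By \eqref{e:Fholder}, $|\bar F_\tau(\omega)-F_\tau(\omega,y)|\le C_1s(\omega)$ on the enlarged set. In particular, $\bar F_\tau$ vanishes outside $O$. Truncate $\bar F_\tau$ at the levels $\pm4B\eta$. By Step~I this preserves these properties, and it yields an element of $\mathcal K$.

The resulting map of $\mathcal K$ into itself is continuous, by Lemma~\ref{l:u}. By Schauder's theorem it has a fixed point $\tau$. For the associated $w$, we have $|\Delta_w(\omega,y)|\le C_1\tilde b(\omega)s(\omega)$ at every end. For fixed $\eta$, the function $s$ is bounded away from zero on the ends. So we may replace $w$ by a close Lipschitz approximation from Lemma~\ref{l:lip}.
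\end{proof}

\subsection{Tunneling}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Apply Lemma~\ref{l:fixed} with $\zeta=1/j$ and a sufficiently small $\eta_j\to0$. This gives $w_j$. Let $G_j$ be the corresponding set $G$. By Lemma~\ref{l:pairs}, we may take $c(B,Q)=\kappa/(100C_0)$. It remains to prove $(\star)$.

Let $\omega$ and $\psi_j$ be as in $(\star)$, and let $E_j$ be the eigenvalue of $\psi_j$. Choose a resonant pair $(\omega,y)$, where $y=y_j\to\infty$. Let $U$ be the function from Lemma~\ref{l:u} for the end $(\omega,y)$. Let $U'$ be the function for the end $(T^y\omega,-y)$, translated so that $U'(y)=1$ and $U'(0)=0$.

The Wronskian of $U$ and $U'$ is constant on $[0,y]$, so $U(y-1)=U'(1)=:t$. By \eqref{e:u} at both ends, $s(\omega)=o(|t|)$ and $s(T^y\omega)=o(|t|)$. The errors made by cutting off $U$ and $U'$ at their outer endpoints are $O(s(\omega))$ and $O(s(T^y\omega))$. Thus Lemma~\ref{l:fixed} gives, for $H=H_{f+w_j,\omega}$,
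$$
\|(H-\xi)U-t\delta_y\|=o(|t|),\qquad\|(H-\xi)U'-t\delta_0\|=o(|t|).
$$
Pairing with $\psi_j$, we find
$$
(E_j-\xi)\langle\psi_j,U\rangle=t(\psi_j(y)+o(1)),\qquad(E_j-\xi)\langle\psi_j,U'\rangle=t(\psi_j(0)+o(1)).
$$
Multiply the first equation by $\langle\psi_j,U'\rangle$ and the second by $\langle\psi_j,U\rangle$, subtract, and divide by $t$. The result is
\begin{equation}\label{e:balance}
\psi_j(0)\langle\psi_j,U\rangle=\psi_j(y)\langle\psi_j,U'\rangle+o(1).
\end{equation}

Pass to a subsequence along which $T^y\omega\to\omega_*\in K$, $\psi_j\rightharpoonup\psi$, and $\psi_j(\cdot+y)\rightharpoonup\psi_*$. By \eqref{e:near}, $E(\omega_*)=E(\omega)$. The limits are square summable solutions at this energy, so $\psi=\psi(0)u_\omega$ and $\psi_*=\psi_*(0)u_{\omega_*}$. Also, $U\to u_\omega$ and $U'(\cdot+y)\to u_{\omega_*}$ in norm. Hence \eqref{e:balance} becomes $\|\psi\|^2=\|\psi_*\|^2$. Since $y\to\infty$, we have $\|\psi\|^2+\|\psi_*\|^2\le1$. This proves $(\star)$.
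\end{proof}

\section{Breakdown of Localization I}\label{s:I}

We first translate $(\star)$ into a statement about $\Psi$.

\begin{lemma}\label{l:drop}
In the situation of Proposition~\ref{p:main},
$$
\limsup_{j\to\infty}\Psi(f+w_j)\le\Psi(f)-\tfrac12\,c(B,Q)\,\mu(K)\min_{\omega\in K}\psi_\omega(0)^4 .
$$
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{f,\omega}$ and $\sigma_j=\sigma_{f+w_j,\omega}$. For $\omega\in K$, put $a=\sigma(\{E(\omega)\})=\psi_\omega(0)^2$. By Fatou's lemma, it suffices to show that for every $\omega$,
$$
\limsup_{j\to\infty}\big(\pi(\sigma_j)+\tfrac12a^2\one_{G_j}(\omega)\big)\le\pi(\sigma).
$$
Along indices with $\omega\notin G_j$, this is the upper semicontinuity of $\pi$. So consider indices with $\omega\in G_j$.

The weak limits in $(\star)$ are multiples of $\psi_\omega$. Hence $\limsup\sigma_j(\{E_j\})\le a/2$ whenever $E_j\to E(\omega)$. Given $\e>0$, we can therefore choose an interval $J$ around $E(\omega)$ with $\sigma(\partial J)=0$ and $\sigma(J)\le a+\e$ such that, for large $j$, all atoms of $\sigma_j$ in $J$ have mass at most $a/2+\e$. Then
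$$
\limsup\pi(\sigma_j|_J)\le(a/2+\e)(a+\e),\qquad\limsup\pi(\sigma_j|_{\R\setminus J})\le\pi(\sigma)-a^2 .
$$
Add these inequalities and let $\e\to0$.
\end{proof}

The continuity points of an upper semicontinuous function on a Banach space form a residual set. If the function is nonnegative and each set $\{\,\cdot<\e\}$ is dense, then it vanishes on a residual set.

\begin{proof}[Proof of Theorem~\ref{t:holder}]
Let $f$ be a continuity point of $\Psi$ on $c^\alpha$. If $N_f(\{2L_f>\alpha\chi\})>0$, then Lemma~\ref{l:famB} provides a tunable family, and Lemma~\ref{l:drop} contradicts continuity. So
\begin{equation}\label{e:bound}
L_f\le\alpha\chi/2\quad N_f\text{-almost everywhere}.
\end{equation}
For subshifts, $\chi=1$. It follows that almost surely no $\sigma_{f,T^n\omega}$ charges $\{L_f>\alpha/2\}$, so this set contains no eigenvalue. The bound on eigenfunctions now follows from Lemma~\ref{l:upper}.
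\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sub}]
For every $0<\alpha<1$, the space $c^\alpha$ embeds continuously and densely in $c^\vartheta$. By \eqref{e:bound}, the set $\{\Phi\le\alpha\chi/2\}$ is dense in $c^\vartheta$ for every $\alpha$. By (H4), $|\CZ_f|=0$ on the dense set of non-constant Lipschitz functions. By Lemma~\ref{l:usc}, we get $\Phi(f)=|\CZ_f|=0$ on a residual set. This proves (2), and it excludes absolutely continuous spectrum.

It remains to show that $\Psi$ vanishes at each of its continuity points $f_0\in c^\vartheta$. Suppose that $\Psi(f_0)=3\gamma>0$. Let $f$ be a non-constant Lipschitz function so close to $f_0$ that $\Psi(f)\ge2\gamma$. Since $\pi(\sigma)$ is at most the largest atom of a probability measure $\sigma$, the measure $\sigma_{f,\omega}$ has an atom of mass at least $\gamma$ on a set of $\omega$ of measure at least $\gamma$.

By (H4), $N_f(\CZ_f)=0$. So almost surely these atoms lie in $\{L_f>0\}$, and their eigenfunctions obey \eqref{e:decay}. For each such eigenfunction, $2L_f(E)>\alpha\chi$ and $\|\psi\|_*^2\le2$ once $\alpha$ is small enough. Hence there is $\alpha>0$, depending on $f$, for which Lemma~\ref{l:famA} applies with $B=1/\gamma$ and with $\gamma/2$ in place of $\gamma$.

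Proposition~\ref{p:main} and Lemma~\ref{l:drop} now give functions $w_j$ that tend to zero in $c^\alpha$, and hence in $c^\vartheta$, such that
$$
\limsup_{j\to\infty}\Psi(f+w_j)\le\Psi(f)-c_\gamma .
$$
Here $c_\gamma>0$ depends only on $\gamma$ and $C_0$, and not on $f$ or $\alpha$. Since $f$ can be taken arbitrarily close to $f_0$, this contradicts the continuity of $\Psi$ at $f_0$.
\end{proof}

\section{Breakdown of Localization II}\label{s:II}

In this section $\Omega$ is a subshift, so $\beta=\alpha$. We need three further facts. Locally constant functions are dense in $c^\alpha$. For every periodic point $q$, the spectrum of $H_{f,q}$ lies in $\Sigma_f$ \cite[Section~2]{ADZ1}. Finally, $L_f$ is continuous on $\R$ when $f$ is locally constant; this follows from the theorem of Backes, Brown and Butler \cite{BBB}, as recorded in \cite[Section~6.1]{ADZ1}.

For each compact interval $J$ with rational endpoints, fix a smooth function $\varphi_J$ that is nonzero exactly on the interior of $J$. For $p>0$, put
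$$
\CM_{J,p}(f,\omega)=\sup_t\sum_{i=0,1}\sum_n(1+|n|)^p\big|\langle\delta_n,e^{-itH_{f,\omega}}\varphi_J(H_{f,\omega})\delta_i\rangle\big|^2 .
$$
This is lower semicontinuous in $f$. Let $\CU_J$ be the set of $f\in c^\alpha$ with the following two properties: the mean of $2L_f$ over $J$ exceeds $\alpha$, and there is a periodic point $q$, of some period $k$, such that $|\mathrm{tr}\,A^E_k(q)|<2$ for all $E\in J$. By Lemma~\ref{l:usc}, $\CU_J$ is open. Put $c_*=c(2,4)$.

\begin{lemma}\label{l:dense}
For all $p,M>0$, the set of $f\in\CU_J$ with $\mu\{\CM_{J,p}(f,\cdot)>M\}>c_*/4$ is open and dense in $\CU_J$.
\end{lemma}

\begin{proof}
Openness follows from Fatou's lemma. For density, let $f\in\CU_J$ be locally constant. It is not constant, since $J\subset\Sigma_f$ and $L_f$ does not vanish on $J$. As $L_f$ is continuous and $\Sigma_f$ is the support of $N_f$, Lemma~\ref{l:famB} applies with $I_0$ the interior of $J$. Let $K$, $w_j$, $G_j$ be given by that lemma and Proposition~\ref{p:main}.

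Put $Z=\frac1X\sum_{0\le x<X}\one_K\circ T^x$ and $Y_j=\bigcup_{0\le x<X}T^{-x}G_j$. Since $G_j\subset K$,
$$
c_*\mu(K)\le\mu(G_j)\le\int_{Y_j}Z\,d\mu\le\mu(K)\mu(Y_j)+\|Z-\mu(K)\|_{L^1}.
$$
By the ergodic theorem, we can fix $X$ such that $\mu(Y_j)\ge c_*/2$ for all $j$.

For large $j$, the function $f+w_j$ is Lipschitz and non-constant. By (H4) and Proposition~\ref{p:decay}, for almost every $\omega$ all the corresponding operators $H_{f+w_j,\omega}$ have pure point spectrum. We claim that such an $\omega$ lies in $Y_j\cap\{\CM_{J,p}(f+w_j,\cdot)\le M\}$ for only finitely many $j$. The claim implies that the measure of this set tends to zero, which proves the lemma.

Suppose that the claim fails. Pass to a subsequence along which $T^x\omega\in G_j$ for a fixed $x$. Averaging over time gives
\begin{equation}\label{e:wiener}
\sum_\psi\varphi_J(E_\psi)^2\big(\psi(0)^2+\psi(1)^2\big)\sum_n(1+|n|)^p\psi(n)^2\le M,
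\end{equation}
where the sum is over an orthonormal basis of eigenfunctions of $H_{f+w_j,\omega}$.

The sum of the spectral measures of $\delta_0$ and $\delta_1$ for $H_{f,\omega}$ has an atom at $E_0=E(T^x\omega)$, say of mass $a>0$. By weak convergence, there are intervals shrinking to $E_0$ to which the corresponding measures for $H_{f+w_j,\omega}$ give mass at least $a/2$. Since $\varphi_J(E_0)\ne0$, \eqref{e:wiener} yields normalized eigenfunctions $\psi_j$ whose eigenvalues tend to $E_0$ and for which $\sum_n(1+|n|)^p\psi_j(n)^2$ is bounded. Such a sequence has a limit point in norm. This contradicts $(\star)$ at $T^x\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
By Lemma~\ref{l:dense}, there is a residual set of $f\in c^\alpha$ with the following property: whenever $f\in\CU_J$ and $p>0$ is rational, $\CM_{J,p}(f,\cdot)=\infty$ on a set of measure at least $c_*/4$.

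The operator $H_{f,\omega}$ is bounded on $\ell^2$ with the weight $(1+|n|)^p$, and $\delta_2=(H_{f,\omega}-V_\omega(1))\delta_1-\delta_0$. So finiteness of $\CM_{J,p}(f,\omega)$ implies finiteness of $\CM_{J,p}(f,T\omega)$. By ergodicity, $\CM_{J,p}(f,\omega)=\infty$ almost surely, simultaneously for the countably many $(J,p)$ in question.

Let $I$, $E$, $q$ be as in the theorem, and let $k$ be the period of $q$. The spectrum of $H_{f,q}$ is the closure of the finitely many intervals on which $|\mathrm{tr}\,A_k^{E'}(q)|<2$. Hence a one-sided open neighborhood of $E$ lies in $I$ and in one of these intervals. We have
$$
\frac1t\int_0^t\log|x\pm s|\,ds\ge\log|x|-C\min(1,t/|x|).
$$
By the Thouless formula and dominated convergence, the mean of $2L_f$ over this neighborhood exceeds $\alpha$ if the neighborhood is short enough. So $f\in\CU_J$ for some $J\subset I$.

Finally, $\varphi_J(H)=\varphi_J(H)\one_I(H)$, and $\varphi_J(H)$ is bounded on the weighted space because $\varphi_J$ is smooth. If the supremum in the theorem were finite, then $\CM_{J,p'}(f,\omega)$ would be finite for every $p'\le p$, a contradiction.
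\end{proof}

\section{Applications}\label{s:app}

We start with the Bernoulli--Anderson model. Let $\mathrm{var}_n\,g$ be the largest oscillation of $g$ on a cylinder determined by the coordinates $|k|<n$.

\begin{coro}
Let $\mu$ be a non-degenerate Bernoulli measure on $\{0,1\}^\Z$, and let $\lambda\ne0$. Consider the potentials $\lambda\omega_n+g(T^n\omega)$.
\begin{enumerate}
\item For every $\e>0$, there is $g$ with $\|g\|_\infty<\e$ and $\mathrm{var}_n\,g\le\e e^{-n/\log n}$ for $n\ge3$, such that the spectrum is almost surely purely singular continuous.
\item There is $\alpha>0$ such that, for some $g$ with arbitrarily small $\|g\|_\alpha$, the spectrum is almost surely pure point with exponentially decaying eigenfunctions, while all positive moments are unbounded in the sense of Theorem~\ref{t:dyn}.
\end{enumerate}
\end{coro}

\begin{proof}
Part (1) is a case of Theorem~\ref{t:sub}. For (2), the function $\lambda\omega_0$ has positive exponent almost everywhere on $[-2,2]$, which is the spectrum of a fixed point. So it lies in the open set $\CU_{[-1,1]}$ when $\alpha$ is small. Apply Theorem~\ref{t:dyn} and Proposition~\ref{p:decay}.
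\end{proof}

Next we fix $\alpha$ and increase the coupling.

\begin{coro}\label{c:large}
Let $0<\alpha<1$, let $f_0\in c^\alpha$ be non-constant, and let $\lambda$ be large. For generic $f\in c^\alpha$ with $\|f-\lambda f_0\|_\infty<1$, the function $L_f$ is discontinuous on a subset of $\Sigma_f$ of positive Lebesgue measure. Moreover, almost surely the spectrum is pure point, while all positive moments are unbounded in the sense of Theorem~\ref{t:dyn}.
\end{coro}

\begin{proof}
Let $q$ be a fixed point. We have
$$
\int(E-f(q))^2\,dN_f(E)=2+\int(f-f(q))^2\,d\mu\ge c\lambda^2,
$$
and $|E-f(q)|\le C\lambda$ on $\Sigma_f$. So $N_f$ gives mass at least $c'$ to $\{|E-f(q)|\ge c'\lambda\}$, for some $c'>0$ independent of $\lambda$. By the Thouless formula, the mean of $L_f$ over $f(q)+[-2,2]$, which is the spectrum of $H_{f,q}$, is at least $c'\log\lambda-C$.

Thus $2L_f>\alpha$ on a subset of this interval of positive measure, and Theorem~\ref{t:dyn} applies. By Theorem~\ref{t:holder}, the set $\{2L_f\le\alpha\}$ is dense in $\Sigma_f$. So $L_f$ is discontinuous at every point of that subset.
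\end{proof}

A large deviation estimate that is uniform on a compact interval forces $\frac1n\int\log\|A_n^E\|\,d\mu$ to converge uniformly there, and hence forces $L_f$ to be continuous. So for the functions in Corollary~\ref{c:large}, no such estimate holds near the points of discontinuity.

Finally, we consider the smooth examples. Here the sampling functions and their moduli of continuity live on the torus itself.

\begin{theorem}
Let $T$ be a hyperbolic automorphism of $\R^m/\Z^m$ given by a matrix in $\mathrm{SL}(m,\Z)$, let $\mu$ be Lebesgue measure, and put $\chi=\log\max(\|T\|,\|T^{-1}\|)$. Then Theorem~\ref{t:sub} holds as stated, and Theorem~\ref{t:holder} holds with $\alpha\chi/2$ in place of $\alpha/2$.
\end{theorem}

\begin{proof}
Property (H1) is clear. Define $\CF(J)$ by means of a Markov partition of small diameter, with boundary points assigned in any Borel way. Hyperbolicity gives (H2). The coding carries $\mu$ to the measure of maximal entropy of a mixing subshift of finite type \cite{Bow}, which gives (H3). Property (H4) is contained in \cite[Theorem~7.1]{ADZ1}. Sections~\ref{s:prelim}--\ref{s:I} use nothing else.
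\end{proof}

In particular, for the Arnold cat map and any sub-H\"older modulus $\vartheta$, the spectrum is almost surely purely singular continuous for generic $f\in c^\vartheta$. For generic $f\in c^\alpha$, almost surely every eigenvalue satisfies $L_f(E)\le\frac\alpha2\log\frac{3+\sqrt5}2$.

\end{document}
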